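\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Wem}[3]{W^{1,#1}(#2;#3)}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ud}{\,\mathrm{d}}

\begin{document}
\title{Homotopy types of Sobolev mapping spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the weak homotopy type of the space $\Wem pMN$ of Sobolev maps between compact manifolds for $1\le p<\dim M$, answering a question of Brezis and Li. It is that of the space of continuous maps from $M$ to the Postnikov stage of $N$ in which the homotopy groups of order $[p]$ and higher have been killed.
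\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Variational problems for maps between manifolds $M$ and $N$ are posed in the Sobolev space $\Wem pMN$, and the topology of this space is a source of critical points. Its path components lead to minimization problems and its higher homotopy groups to min-max problems. When $p\ge \dim M$, smoothing reduces this topology to that of the space of continuous maps, see \cite{pal66,sch83,bre95}. When $p<\dim M$, Sobolev maps have singularities, and these can be created, moved and removed along continuous paths.

In the latter range the path components are well understood. White \cite{whi88} showed that a Sobolev map has a well defined homotopy class on low dimensional skeleta of $M$. Brezis and Li \cite{bre01} began the systematic study of $\pi_0(\Wem pMN)$ and proved, among other things, that the space is path connected for $p<2$. Hang and Lin \cite{han03} classified the components in general: two maps lie in the same one if and only if they are homotopic on generic skeleta of dimension $[p]-1$. For fractional spaces see Bousquet \cite{bou08}. Soultanis \cite{sou13,sou15} studied a finer relation, homotopy outside sets of small $p$-capacity, which makes sense between metric spaces.

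In the introduction of \cite{bre01}, Brezis and Li asked for the groups $\pi_i(\Wem pMN)$, $i\ge1$, starting with the fundamental group and with the range $1\le p<2$. For some targets, such as the circle when $p\ge2$, these can be read off from lifting theorems. We know of no earlier general result beyond $\pi_0$. In this paper we answer the question for all $M$, $N$, $i$ and $p<\dim M$.

\subsection{Main results}
Let $M$ be a compact connected Riemannian manifold of dimension $m$, with or without boundary, let $N$ be a closed connected submanifold of a Euclidean space, and let $1\le p<m$. The space $\Wem pMN$ carries the norm topology.

We write $N\to\tau_jN$ for the $j$th \emph{Postnikov stage} of $N$. This map induces isomorphisms on $\pi_i$ for $i\le j$, and $\pi_i(\tau_jN)=0$ for $i>j$. Thus $\tau_0N$ is weakly contractible and $\tau_1N$ is a $K(\pi_1(N),1)$.

\begin{theorem}\label{main}
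The space $\Wem pMN$ is weakly homotopy equivalent to the space $C(M;\tau_{[p]-1}N)$ of continuous maps. Under this equivalence the inclusion of $C^\infty(M;N)$ corresponds to composition with $N\to\tau_{[p]-1}N$.
\end{theorem}

By obstruction theory, the components of $C(M;\tau_{[p]-1}N)$ correspond to the homotopy classes of those maps from the $([p]-1)$-skeleton of $M$ to $N$ which extend to the $[p]$-skeleton. On $\pi_0$ we therefore get back the description of Hang and Lin. For the higher groups we have the following consequences.

\begin{corollary}\label{groups}
\noindent
\begin{itemize}
\item[(a)] $\pi_i(\Wem pMN,u)=0$ for every $u$ and every $i\ge[p]$.
\item[(b)] If $2\le p<3$, the path components correspond to the conjugacy classes of homomorphisms $\varrho:\pi_1(M)\to\pi_1(N)$. The component of $\varrho$ is aspherical, and its fundamental group is the centralizer of the image of $\varrho$.
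\item[(c)] If $n+1\le p<n+2$, then $\pi_i(\Wem pM{S^n})\cong H^{n-i}(M;\Z)$ for all $i\ge0$.
\item[(d)] If $p\le q<m$, the inclusion $\Wem qMN\subset \Wem pMN$ is a weak homotopy equivalence if and only if $\pi_i(N)=0$ for $[p]\le i<[q]$.
\end{itemize}
\end{corollary}

For example, $\Wem p{S^4}{S^2}$ has the weak homotopy type of $\mathbb{CP}^\infty$ when $3\le p<4$. If the Postnikov stage is trivial, the word ``weak'' can be dropped.

\begin{theorem}\label{contr}
The space $\Wem pMN$ is contractible if and only if $\pi_i(N)=0$ for $1\le i\le[p]-1$. In particular it is contractible whenever $1\le p<2$.
\end{theorem}

\subsubsection*{First part: Sections 2-3} The analytic part of the proof starts from the idea of \cite{sou13}. There a homotopy of Sobolev maps is treated as a single map on $M\times[0,1]$, which is continuous after a set $E\times[0,1]$ is removed, with $E$ of small $p$-capacity. Averaging over perturbations of a skeleton gives a skeleton that misses $E$, and on it one has a classical homotopy \cite[Section 4.2]{sou13}.

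An example in the same section shows that not every path in $\Wem pMN$ is of this kind. We therefore let the exceptional set move with the parameter. After mollification, a family $(u_t)_{t\in T}$ of Sobolev maps is a continuous map on $T\times M$. Its values are close to $N$ outside a set whose slices have small $p$-capacity. In general no skeleton of $M$ misses all the slices, as the family $u_t(x)=(x-t)/|x-t|$ shows. So we average over perturbations of a $[p]$-dimensional complex which is spread over $T\times M$. The main difficulty is to project $T\times M$ onto this complex so that \emph{every} slice of the projection is a Sobolev map, with uniform bounds and continuous dependence on $t$. The outcome, Theorem \ref{approx}, is that every compact family can be deformed to one that factors through a $[p]$-dimensional complex.

For a single map, approximation by way of a generic skeleton is due to Bethuel \cite{bet91} and Hang and Lin \cite{han03}, and goes back to the deformation theorem of Federer and Fleming \cite{fed60}. Our way of making a singular set transverse to all slices is akin to Thurston's jiggling \cite{thu74}.

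\subsubsection*{Second part: Sections 4-5} Theorem \ref{approx} has two topological consequences. Attaching cells of dimension greater than $p$ to the target does not change the weak homotopy type of the Sobolev space. Once enough cells are attached, Sobolev maps and continuous maps have the same weak homotopy type. Together these prove Theorem \ref{main}.

\subsection*{Outline}
\subsubsection*{Section 1} The rest of this section contains the facts on mollifiers and on Postnikov stages that we need.
\subsubsection*{Sections 2 and 3} Section 2 constructs Sobolev partitions of unity of multiplicity $[p]+1$ which depend continuously on a parameter. Section 3 uses them to approximate families of maps.
\subsubsection*{Sections 4 and 5} Theorem \ref{main} and Corollary \ref{groups} are proved in Section 4. Section 5 contains the proof of Theorem \ref{contr} and some open questions.

\subsubsection*{Notation and convention} Throughout,
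$$k=[p],\qquad\text{so that}\qquad k\le p<k+1\le m.$$
We assume that $M$ has no boundary; Remark \ref{bdry} reduces the general case to this one. We embed $M$ isometrically in some $\R^\ell$ and write $B(x,r)=\{y\in M:|x-y|<r\}$. The volume of $E\subset M$ is $|E|$. Nearest point projections are denoted by $\pi_M$ and $\pi_N$. The norm $\|\cdot\|$ is that of $W^{1,p}$, and $W(S)=\Wem pMS$ for compact $S\subset\R^\nu$.

We often use the following standard fact. If $f_j\to f$ in $C^1$ near $S$ and $u_j\to u$ in $W(S)$, then $f_j\circ u_j\to f\circ u$ in $W^{1,p}$.

A simplicial complex $K$ with vertex set $A$ is realized in $\R^A$ by barycentric coordinates, and $|b|=\sum_a|b_a|$ for $b\in\R^A$. The $k$-skeleton is $K^k$. Simplices $\sigma$ are closed, $\mathring\sigma$ is the relative interior, and $\int_\sigma$ refers to Lebesgue measure on $\sigma$ normalized to have mass one.

\subsection{Mollification and the exceptional set}
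Fix a small $r_0\in(0,1]$ depending on $M$. Fix also a smooth $\eta:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1/2]$ and is supported in $[0,1)$. For $0<r\le r_0$ put
\[ S_ru(x)=\frac{\int_M\eta(|x-y|/r)u(y)\ud y}{\int_M\eta(|x-y|/r)\ud y},\qquad \omega_ru(x)=S_r\big(|u-S_ru(x)|\big)(x). \]
The maps $(u,r)\mapsto S_ru\in C^1$ and $(u,r)\mapsto\omega_ru\in C^0$ are continuous on $L^1\times(0,r_0]$. As $r\to0$ we have $S_ru\to u$ in $W^{1,p}$, uniformly on compact subsets of $W^{1,p}$, and likewise in $C^0$. Moreover
\begin{equation}\label{moll}
|\nabla S_ru|\le \frac Cr\|u\|_\infty,\qquad \omega_ru(x)^p\le Cr^{p-m}\int_{B(x,2r)}|\nabla u|^p,
\end{equation}
the second by the Poincar\'e inequality. The point $S_ru(x)$ lies in the convex hull of the essential range of $u|_{B(x,r)}$, and within distance $\omega_ru(x)$ of that range.

For a given $\varepsilon>0$ define the \emph{exceptional set} and its neighbourhood by
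\[ E_r(u)=\{\omega_ru\ge\varepsilon\},\qquad E_r^+(u)=\{x\in M:\dist(x,E_r(u))<r\}. \]

\begin{lemma}\label{thin}
We have $r^{-p}|E_r^+(u)|\to0$ as $r\to0$, uniformly for $u$ in a compact subset of $W^{1,p}$.
\end{lemma}
\begin{proof}
Let $L>0$. By \eqref{moll}, each $x\in E_r^+(u)$ satisfies
\[ \varepsilon^p\le Cr^{p-m}\int_{B(x,3r)}|\nabla u|^p\le C'r^pL+Cr^{p-m}\int_{B(x,3r)}(|\nabla u|^p-L)_+. \]
If $C'r^pL\le\varepsilon^p/2$, integration in $x$ gives
$$r^{-p}|E_r^+(u)|\le C\varepsilon^{-p}\int_M(|\nabla u|^p-L)_+.$$
The right hand side tends to zero as $L\to\infty$, uniformly on compact sets.
\end{proof}

In particular $E_r(u)$ has small $p$-capacity. The lemma says more than this, which is what lets us treat integer $p$.

\subsection{Weak equivalences and Postnikov stages}
From now on $T=[0,1]^n$, $n\ge0$, and $J=(\partial T\times[0,1])\cup(T\times\{1\})$.

\begin{lemma}\label{crit}
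Let $\iota:\mathcal A\to\mathcal B$ be continuous. Suppose that for every $n$, and all continuous $u:T\to\mathcal B$ and $u':\partial T\to\mathcal A$ with $u|_{\partial T}=\iota\circ u'$, there are continuous maps $H:T\times[0,1]\to\mathcal B$ and $H':J\to\mathcal A$ with the following properties: $H(\cdot,0)=u$, $H'(\cdot,0)=u'$, and $H|_J$ is homotopic to $\iota\circ H'$ relative to $\partial T\times\{0\}$. Then $\iota$ is a weak homotopy equivalence.
\end{lemma}
\begin{proof}
The discs $T\times\{0\}$ and $J$ are homotopic in $T\times[0,1]$ relative to their common boundary. So $u$ is homotopic, relative to $\partial T$, to a map which factors through $\iota$ and whose lift extends $u'$. This is the usual criterion for a weak equivalence.
\end{proof}

Recall that a pair is \emph{$k$-connected} if its relative homotopy groups vanish in degrees $\le k$. We regard $\R^\nu$ as a subspace of $\R^{\nu'}$ when $\nu\le\nu'$.

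\begin{lemma}\label{tower}
There are compact polyhedra $P_j\subset\R^{\nu_j}$ and open sets $O_j\subset\R^{\nu_j}$, $j\ge1$, with $N\subset P_j\subset O_j\subset P_{j+1}$, such that
\begin{itemize}
\item[(i)] the pairs $(P_j,N)$ and $(O_j,N)$ are $k$-connected;
\item[(ii)] every map $S^i\to P_j$ with $i\ge k$ is null-homotopic in some $P_{j'}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $P_1$ be a polyhedral neighbourhood of $N$ which deformation retracts to $N$. Given $P_j$, let $O_j$ be the interior of a regular neighbourhood of $P_j$ in $\R^{\nu_j}$. Let $P_{j+1}$ be the simplicial mapping cone of a simplicial map $S^i\to\overline{O_j}$, $i\ge k$, with the new vertices placed on new coordinate axes. Up to homotopy we have attached a cell of dimension at least $k+1$, so (i) holds. The homotopy groups of a finite complex are countable. A diagonal enumeration therefore lets us choose the attaching maps so that (ii) holds.
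\end{proof}

The union $P=\bigcup_jP_j$, with the direct limit topology, is a model for $\tau_{k-1}N$. The weak homotopy type of $C(M;P)$ does not depend on the model, since $M$ is a finite complex.

\section{Sobolev partitions of unity}

A continuous partition of unity on $M$ with small supports has multiplicity at least $m+1$. In the class $W^{1,p}$ the multiplicity can be lowered to $k+1$. Here we do this continuously in a parameter.

\subsection{The statement}
Let $Z$ be a metric space and $h:Z\to(0,r_0]$ a continuous function. Let $\lambda_a:Z\times M\to[0,1]$, $a\in A$, be continuous functions with locally finite supports. Suppose that each index has a \emph{colour} $c(a)\in\{1,\dots,Q\}$, and that
\begin{itemize}
\item[(P1)] $\max_a\lambda_a=1$ everywhere;
\item[(P2)] distinct indices of the same colour have disjoint supports;
\item[(P3)] $z\mapsto\lambda_a(z,\cdot)$ is continuous into $C^1(M)$, and $|\nabla\lambda_a(z,\cdot)|\le\Lambda_0/h(z)$.
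\end{itemize}
Since $M$ is compact, only finitely many indices occur near any given $z$. Let $\sigma(z,x)\subset\R^A$ be the simplex spanned by $\{a:\lambda_a(z,x)>0\}$.

\begin{proposition}\label{part}
There is a continuous map $Z\ni z\mapsto\mu_z\in\Wem pM{\R^A}$ with the following properties for every $z$, where $h=h(z)$.
\begin{itemize}
\item[(a)] For almost every $x$, the point $\mu_z(x)$ lies in a face of $\sigma(z,x)$ of dimension at most $k$.
\item[(b)] If $\sigma$ is a simplex of dimension at most $k$, $\varphi:\sigma\to[0,\infty]$ is Borel and $B$ is a ball of radius $4h$, then
\[ \int_{B\cap\mu_z^{-1}(\mathring\sigma)}\varphi(\mu_z)\,(1+h|\nabla\mu_z|)^p\ud x\le Ch^m\int_\sigma\varphi. \]
\end{itemize}
The constant $C$ depends only on $M$, $p$, $Q$ and $\Lambda_0$.
\end{proposition}

The idea is to keep only the $k+1$ largest of the numbers $\lambda_a$. This is singular where the $k+2$ largest coincide. We first add an oscillating term which makes such coincidences nondegenerate on every slice.

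\subsection{The construction}
We may assume $Q\ge k+2$. Take a smooth triangulation of $M$, send its vertices to points of $\R^m$ in general position, and extend linearly. This gives a Lipschitz map $\zeta:M\to\R^m$ which is bilipschitz on each $m$-simplex.

Put $e_0=0$ and choose $e_1,\dots,e_Q\in\R^m$ generically. Then any $m+1$ or fewer of the points $\pm e_0,\dots,\pm e_Q$ with distinct indices are affinely independent. For a large constant $\Lambda$ and $1\le c\le Q$ set
\[ \theta_c(z,x)=\dist\Big(\frac{\Lambda}{h(z)}\langle e_c,\zeta(x)\rangle,\Z\Big)\in[0,\tfrac12],\qquad \psi_c=\theta_c+\sum_{c(a)=c}\lambda_a,\qquad\psi_0=\tfrac12. \]

\begin{lemma}\label{nondeg}
The constant $\Lambda=\Lambda(M,Q,\Lambda_0)$ can be chosen so that the following holds. Let $I\subset\{1,\dots,Q\}$ have between $1$ and $k+1$ elements, let $d\in\{0,\dots,Q\}\setminus I$, and put $G=(\psi_c-\psi_d)_{c\in I}$. Then for every $z$, every ball $B$ of radius $4h$ and every Borel set $S\subset\R^I$,
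\[ |\{x\in B:G(z,x)\in S\}|\le Ch^m\mathcal L^{\#I}(S). \]
\end{lemma}
\begin{proof}
It suffices to work in one $m$-simplex of $M$, with $w=\zeta(x)$ as a coordinate. The part of $B$ in this simplex has diameter at most $Ch$. The hyperplanes $\Lambda h^{-1}\langle e_c,w\rangle\in\frac12\Z$ cut it into a number of pieces which is bounded in terms of $\Lambda$, $Q$ and $M$. On each piece
$$G=\Lambda h^{-1}\mathsf Aw+G_0(w).$$
Here $\mathsf A$ is a matrix with rows $\pm e_c\pm e_d$, the sign of $e_d$ being the same in all rows. By (P2) and (P3), $G_0$ is $C_0/h$-Lipschitz with $C_0$ independent of $\Lambda$.

Since $\#I+1\le k+2\le m+1$, the map $\mathsf A:\R^m\to\R^I$ is onto. It belongs to a finite list that does not depend on $\Lambda$. Let $\Pi$ be the orthogonal projection to $\ker\mathsf A$. As $(\mathsf A,\Pi)$ is a linear isomorphism, for large $\Lambda$ the map
\[ w\mapsto(G(w),\Lambda h^{-1}\Pi w)\in\R^I\times\ker\mathsf A \]
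multiplies distances on the piece by at least $1/h$. It sends the part where $G\in S$ into the product of $S$ and a ball of bounded radius. The estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{part}]
Let $\psi_*$ be the maximum of $1/2$ and the $(k+2)$th largest of $\psi_1,\dots,\psi_Q$. Put
\[ F_a=(\lambda_a+\theta_{c(a)}-\psi_*)_+,\qquad F=(F_a)_{a\in A},\qquad \mu_z=\frac{F(z,\cdot)}{|F(z,\cdot)|}. \]
If $\lambda_a=0$ then $F_a=0$. If $\lambda_a>0$ then $F_a=(\psi_{c(a)}-\psi_*)_+\le1$. The functions $F_a(z,\cdot)$ are $C/h$-Lipschitz.

Fix $z$. By Lemma \ref{nondeg} with $\#I=1$, the numbers $\psi_0,\dots,\psi_Q$ are distinct at almost every $x$. At such a point let $I=\{c:\psi_c>\psi_*\}$, and let $d$ be the index with $\psi_*=\psi_d$. The nonzero entries of $F$ are exactly the numbers $\psi_c-\psi_d$, $c\in I$. There are two cases:
\begin{itemize}
\item[(1)] $d=0$; then $1\le\#I\le k+1$, and $|F|\ge1/2$ by (P1);
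\item[(2)] $d\ne0$; then $\#I=k+1$.
\end{itemize}
In both cases $0<|F|\le k+1$. This proves (a).

Let $\sigma$, $\varphi$ and $B$ be as in (b), and fix $q$ with $p<q<k+1$. On $\mu_z^{-1}(\mathring\sigma)$ the set $I$ is the set of colours of the vertices of $\sigma$. For each $d$ we apply Lemma \ref{nondeg} and use the coordinates $\rho b$, with $\rho>0$ and $b\in\sigma$, on the positive orthant of $\R^I$. The radial integrals in the two cases are
\[ \int_{1/2}^{k+1}\rho^{\#I-1-q}\ud\rho\qquad\text{and}\qquad\int_0^{k+1}\rho^{k-q}\ud\rho, \]
and both are finite. Hence
\begin{equation}\label{push}
\int_{B\cap\mu_z^{-1}(\mathring\sigma)}\varphi(\mu_z)|F|^{-q}\ud x\le Ch^m\int_\sigma\varphi.
\end{equation}
In particular $|F(z,\cdot)|^{-1}$ is bounded in $L^q(M)$, locally uniformly in $z$. The Lipschitz maps $F/(|F|+\delta)$ converge almost everywhere to $\mu_z$ as $\delta\to0$, and their gradients are bounded by $C/(h|F|)$. So $\mu_z\in W^{1,q}$ and
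$$1+h|\nabla\mu_z|\le C/|F|.$$
Since $|F|^{-p}\le C|F|^{-q}$, (b) follows from \eqref{push}.

Finally let $z_j\to z$. Then $\psi_c(z_j,\cdot)\to\psi_c(z,\cdot)$ uniformly. The gradients converge at every $x$ where $\zeta$ is differentiable and $\zeta(x)$ is off the hyperplanes used in Lemma \ref{nondeg}, hence almost everywhere. If the numbers $\psi_c(z,x)$ are distinct, their order does not change near $(z,x)$, so $F$ is given there by one and the same formula. Therefore $\mu_{z_j}\to\mu_z$ and $\nabla\mu_{z_j}\to\nabla\mu_z$ almost everywhere. The sequence is bounded in $W^{1,q}$, so it converges in $W^{1,p}$.
\end{proof}

\section{Approximating families of maps}

\subsection{The statement}
Let $T\ni t\mapsto u_t\in\Wem pM{\R^\nu}$ be continuous, with $\sup_t\|u_t\|_\infty<\infty$. For $\varepsilon>0$ let $R_t(x)$ denote the essential range of $u_t$ on $B(x,\varepsilon)$.

\begin{theorem}\label{approx}
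For every $\varepsilon>0$ there exist a finite simplicial complex $K\subset\R^A$, a smooth map $\Psi:\R^A\to\R^\nu$, and continuous families $t\mapsto\kappa_t\in C^1(M;\R^A)$ and $t\mapsto\mu_t\in\Wem pM{\R^A}$ with the following properties.
\begin{itemize}
\item[(a)] The maps $\kappa_t$ take values in $K$. If $\sigma(t,x)$ is the smallest simplex containing $\kappa_t(x)$, then $K$ is the union of the $\sigma(t,x)$. For each $t$ we have $\mu_t(x)\in\sigma(t,x)\cap K^k$ almost everywhere.
\item[(b)] For all $t$ and $x$, every point of $\Psi(\sigma(t,x)\cap K^k)$ is within $\varepsilon$ of $R_t(x)$, and every point of $\Psi(\sigma(t,x))$ is within $\varepsilon$ of the convex hull of $R_t(x)$.
\item[(c)] There is a continuous $v:T\times[0,1]\to\Wem pM{\R^\nu}$ with $v_{t,0}=u_t$ and $v_{t,1}=\Psi\circ\mu_t$, such that for all $(t,s)$ we have $\dist(v_{t,s}(x),R_t(x))\le\varepsilon$ almost everywhere.
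\end{itemize}
\end{theorem}

We need two elementary lemmas. The first is a Whitney covering.

\begin{lemma}\label{whitney}
Every open cover of a set $Z\subset\R^{n+1}$ has a countable open refinement $(U_i)$ in which each member meets at most $D=D(n)$ members. There are continuous functions $\alpha_i:Z\to[0,1]$, supported in $U_i$, with $\max_i\alpha_i=1$.
\end{lemma}
\begin{proof}
Let $100\,\delta(z)$ be the supremum of the radii $\le1$ for which the ball about $z$ in $Z$ lies in a member of the cover. Then $\delta$ is positive and $\frac1{100}$-Lipschitz. Take a maximal disjoint family of Euclidean balls with centres $z_i\in Z$ and radii $\delta(z_i)$. The tripled balls cover $Z$. Let $U_i$ be the trace on $Z$ of the quadrupled ball, and let $\alpha_i$ be a cutoff function equal to $1$ on the tripled ball. Intersecting sets $U_i$ have comparable radii, so $D$ is obtained by comparing volumes.
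\end{proof}

The second is a form of the method of conditional expectations \cite{alo16}. It allows us to make infinitely many averaging arguments at once.

\begin{lemma}\label{select}
Let $\sim$ be a symmetric relation on a countable set, in which each element is related to at most $D$ elements. Let $\xi_i$ be independent random variables, and let $X_i\ge0$ be a Borel function of $(\xi_{i'})_{i'\sim i}$ with $\E X_i\le C$. Then the $\xi_i$ can be given values for which $X_i\le(2D)^DC$ for all $i$.
\end{lemma}
\begin{proof}
Fix the variables one at a time. At each stage consider the integral of $X_i$ over the variables that are not yet fixed. The next variable enters at most $D$ of these integrals. By Markov's inequality, with probability at least $1/2$ none of them grows by a factor larger than $2D$ when it is fixed. Choose such a value. Each $X_i$ is affected at most $D$ times.
\end{proof}

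\subsection{Proof of Theorem \ref{approx}}
It suffices to prove the distance bounds in (b) and (c) with $3\varepsilon$ in place of $\varepsilon$. Constants $C$ below depend only on $M$, $p$, $n$ and $\nu$. Put $Z=T\times(0,1]$ and write $z=(t,s)$.

\subsubsection*{Step 1: three scales} Put $\gamma_z=S_{r_0s}u_t$ and $h=h(z)=h_0s$. By \eqref{moll} we can choose $h_0\le\min\{r_0,\varepsilon/13\}$ so small that
\begin{equation}\label{gam}
|\gamma_z(x)-\gamma_z(y)|\le\varepsilon\quad\text{whenever }|x-y|\le12h(z),
\end{equation}
and so that $\pi_M$ is smooth on the $100h_0$-neighbourhood of $M$.

Let $\delta>0$ be a constant which will be fixed in Step 3 in terms of $M$, $p$, $n$ and $\nu$. Since $k\le p$, Lemma \ref{thin} gives a continuous function $r=r(s)$ with $0<r\le h$ and
\begin{equation}\label{small}
(h/r)^kh^{-m}|E_r^+(u_t)|\le\delta\quad\text{for all }(t,s)\in Z.
\end{equation}
Put
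\[ g_z=S_ru_t,\qquad w_z=g_z-\gamma_z,\qquad\omega_z=\omega_ru_t. \]
Then $\|w_z\|\to0$ and $\|\gamma_z-u_t\|\to0$ as $s\to0$, uniformly in $t$.

\subsubsection*{Step 2: the complex} By Lemma \ref{whitney} and continuity we find sets $U_i$, functions $\alpha_i$ and points $z_i=(t_i,s_i)\in U_i$ such that for all $z\in U_i$
\begin{equation}\label{fine}
\begin{gathered}
\tfrac12\le s/s_i\le2,\qquad\|w_z-w_{z_i}\|_{C^1}\le s_i,\\
\|g_z-g_{z_i}\|_\infty\le\varepsilon,\qquad\|\omega_z-\omega_{z_i}\|_\infty\le\varepsilon.
\end{gathered}
\end{equation}
Write $i\sim i'$ if $U_i$ meets $U_{i'}$. Let $h_i$ and $r_i$ be the scales at $z_i$. Note that $h_{i'}\le4h_i$ if $i'\sim i$.

Let $\Gamma_i$ be a maximal $h_i$-separated subset of $M$. For an index $a=(i,y)$ with $y\in\Gamma_i$ put $y_a=y$ and $\lambda_a(z,x)=\alpha_i(z)\beta_a(x)$. Here $\beta_a:M\to[0,1]$ is smooth, equals $1$ on $B(y,h_i)$, is supported in $B(y,2h_i)$, and satisfies $|\nabla\beta_a|\le C/h_i$.

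Each support meets at most $C$ others. So the indices can be coloured with a bounded number of colours in such a way that (P1)--(P3) hold with $\Lambda_0\le C$. Let $\mu_z$ be given by Proposition \ref{part}.

Let $\mathcal K$ be the union of the simplices $\sigma(z,x)$. Let $\mathcal K_i$ be the finite set of simplices of $\mathcal K^k$ all of whose vertices $(i',y)$ have $i'\sim i$. If $z\in U_i$, then every face of $\sigma(z,x)$ of dimension at most $k$ belongs to $\mathcal K_i$.

\subsubsection*{Step 3: avoiding the exceptional sets} For $a=(i,y)$ let $\xi_a$ be uniformly distributed in the ball of radius $h_i$ about the origin of $\R^\ell$, all these variables being independent. Define
\[ \phi:\mathcal K\to M,\qquad\phi(b)=\pi_M\Big(\sum_ab_a(y_a+\xi_a)\Big). \]
For the vertices $a$ of $\sigma(z,x)$ we have $|y_a+\xi_a-x|\le6h(z)$. Hence $\phi$ is well defined, it is smooth near each finite subcomplex, and
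\begin{equation}\label{near}
|\phi(b)-x|\le12h(z)\quad\text{for }b\in\sigma(z,x).
\end{equation}

For $\sigma\in\mathcal K_i$ the map $\phi|_\sigma$ is $Ch_i$-Lipschitz. Its image lies in the ball $B_\sigma=B(y_a,Ch_i)$, where $a$ is a fixed vertex of $\sigma$. The balls $B_\sigma$, $\sigma\in\mathcal K_i$, have bounded overlap. Moreover, for $b\in\sigma$ and Borel $f\ge0$,
\begin{equation}\label{dens}
\E f(\phi(b))\le Ch_i^{-m}\int_{B_\sigma}f.
\end{equation}
Indeed, some coordinate $b_a$ is at least $1/(k+1)$. Given the other variables, the sum defining $\phi(b)$ is then uniformly distributed in a ball of $\R^\ell$ of radius at least $h_i/C$. This ball lies within $Ch_i$ of $M$, so the projected distribution has density at most $Ch_i^{-m}$.

In each $\sigma\in\mathcal K_i$ fix a net of at most $C(h_i/r_i)^k$ points. Choose it so fine that, for all values of the $\xi_a$, each point of $\phi(\sigma)$ is at distance less than $r_i$ from the image of the net. Let $X_i'$ be the number of pairs $(\sigma,b)$, with $\sigma\in\mathcal K_i$ and $b$ in its net, for which $\phi(b)\in E^+_{r_i}(u_{t_i})$. Put also
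\[ W_i=|w_{z_i}|^p+|\nabla w_{z_i}|^p+s_i^p,\qquad X_i''=h_i^m\sum_{\sigma\in\mathcal K_i}\int_\sigma W_i\circ\phi. \]
By \eqref{dens} and \eqref{small},
$$\E X_i'\le C\delta,\qquad\E X_i''\le C\int_MW_i.$$

Apply Lemma \ref{select} to the variables $\xi_i=(\xi_{(i,y)})_{y\in\Gamma_i}$ and the functions $X_i=X_i'/\delta+X_i''/\int_MW_i$. We obtain values of the $\xi_a$, fixed from now on, for which $X_i\le C_1$ for all $i$. The constant $C_1$ does not depend on $\delta$, and we take $\delta=1/(2C_1)$. Then the integer $X_i'$ is zero, so $\phi(\sigma)$ misses $E_{r_i}(u_{t_i})$ for every $\sigma\in\mathcal K_i$.

By \eqref{fine} it follows that $\omega_z(\phi(b))\le2\varepsilon$ for $b\in\sigma(z,x)\cap\mathcal K^k$. By \eqref{near} we have $B(\phi(b),r)\subset B(x,\varepsilon)$ for all $b\in\sigma(z,x)$. Consequently
\begin{equation}\label{good}
\dist\big(g_z(\phi(b)),R_t(x)\big)\le2\varepsilon\quad\text{for }b\in\sigma(z,x)\cap\mathcal K^k,
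\end{equation}
and $g_z(\phi(b))$ lies in the convex hull of $R_t(x)$ for all $b\in\sigma(z,x)$.

\subsubsection*{Step 4: the homotopy} Put
\[ \Phi_z=\phi\circ\mu_z,\qquad v_z=\gamma_z+w_z\circ\Phi_z. \]
The map $z\mapsto v_z$ is continuous from $Z$ to $W^{1,p}$. Since $v_z-g_z\circ\Phi_z=\gamma_z-\gamma_z\circ\Phi_z$, \eqref{gam} and \eqref{near} give
\begin{equation}\label{close}
|v_z-g_z\circ\Phi_z|\le\varepsilon\quad\text{almost everywhere.}
\end{equation}
By \eqref{good}, $v_z(x)$ is within $3\varepsilon$ of $R_t(x)$ for almost every $x$.

We claim that $\|v_z-u_t\|\to0$ as $s\to0$, uniformly in $t$. Write $\mu_{z,a}$ for the components of $\mu_z$. They add up to $1$, and $\nabla\mu_{z,a}=0$ almost everywhere on $\{\mu_{z,a}=0\}$. So at almost every $x$ the gradient of $\sum_a\mu_{z,a}(y_a+\xi_a)$ equals $\sum_a(y_a+\xi_a-x)\otimes\nabla\mu_{z,a}$, summed over the vertices of $\sigma(z,x)$. Hence $|\nabla\Phi_z|\le Ch|\nabla\mu_z|$.

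If $z\in U_i$, then $|w_z|^p+|\nabla w_z|^p\le CW_i$ by \eqref{fine}. Each set $\mu_z^{-1}(\mathring\sigma)$ lies, up to a null set, in a ball of radius $4h$. Proposition \ref{part}(b) now gives
\begin{align*}
\|w_z\circ\Phi_z\|^p&\le C\sum_{\sigma\in\mathcal K_i}\int_{\mu_z^{-1}(\mathring\sigma)}W_i(\phi(\mu_z))(1+h|\nabla\mu_z|)^p\ud x\\
&\le CX_i''\le C(\|w_{z_i}\|^p+s_i^p).
\end{align*}
As $s_i\le2s$, the claim follows from Step 1. Thus $v$ extends continuously to $T\times[0,1]$ by $v_{t,0}=u_t$.

\subsubsection*{Step 5: the end of the homotopy} Now let $z=(t,1)$. Let $K$ be the union of the simplices $\sigma(z,x)$ over all $t\in T$ and $x\in M$. It is finite by compactness. From here on $A$ denotes its vertex set. Put $\mu_t=\mu_z$ and $\kappa_t=\lambda(z,\cdot)/|\lambda(z,\cdot)|$, where $\lambda=(\lambda_a)_a$. Then (a) holds. Near $K$ define
\[ \Psi(b)=\sum_{a=(i,y)\in A}b_a\,g_{z_i}(\phi(b)), \]
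and extend $\Psi$ smoothly to $\R^A$.

By \eqref{fine}, $|\Psi(b)-g_z(\phi(b))|\le\varepsilon$ for $b\in\sigma(z,x)$. So (b) follows from the end of Step 3. Both $v_z$ and $\Psi\circ\mu_t$ are within $\varepsilon$ of $g_z\circ\Phi_z$ almost everywhere, by \eqref{close}. By \eqref{good}, the linear homotopy between them stays within $3\varepsilon$ of $R_t(x)$. Appending it to $v$ and reparametrizing proves (c). \qed

\section{The homotopy type}

Fix $P_j$ and $O_j$ as in Lemma \ref{tower}. Let $\mathcal C_j$ be the space of continuous maps in $W(P_j)$, with the topology given by the norm $\|u\|+\|u\|_\infty$. Give the unions
\[ \mathcal W=\bigcup_jW(P_j),\qquad\mathcal C=\bigcup_j\mathcal C_j \]
the direct limit topologies. These are limits of metric spaces along closed embeddings, as is $P$. So a continuous map from a compact space to any of the three lands in a finite stage. We show that the inclusions
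\begin{equation}\label{zig}
\Wem pMN\longrightarrow\mathcal W\longleftarrow\mathcal C\longrightarrow C(M;P)
\end{equation}
are weak homotopy equivalences, in each case by Lemma \ref{crit}. Whenever Theorem \ref{approx} has been applied, $L\subset K$ denotes the union of the simplices $\sigma(t,x)$ with $t\in\partial T$ and $x\in M$.

\subsection{Enlarging the target}

\begin{proposition}\label{A}
The inclusion $\Wem pMN\to\mathcal W$ is a weak homotopy equivalence.
\end{proposition}
\begin{proof}
Let $u:T\to W(P_j)$ be continuous, with $u_t\in W(N)$ for $t\in\partial T$. Write $N_\delta$ for the closed $\delta$-neighbourhood of $N$ in $\R^{\nu_j}$. Choose $\varepsilon$ so small that the closed $2\varepsilon$-neighbourhood of $P_j$ lies in $O_j$ and $N_{3\varepsilon}$ is a tubular neighbourhood. Apply Theorem \ref{approx} in $\R^{\nu_j}$.

By (b), $\Psi$ maps $(K^k,L^k)$ to $(O_j,N_\varepsilon)$. The latter pair is $k$-connected. By the compression lemma \cite[Lemma 4.6]{hat02} there is a homotopy $\Theta:K^k\times[0,1]\to O_j$, relative to $L^k$, from $\Psi$ to a map into $N_\varepsilon$. Approximate $\Theta$ uniformly by a smooth map $\Theta_1$ on $\R^A\times\R$, and put
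$$\Theta_2(b,s)=\Theta_1(b,s)-\Theta_1(b,0)+\Psi(b).$$
If the approximation is close enough, $\Theta_2$ maps $K^k\times[0,1]$ into $O_j$, and it maps $L^k\times[0,1]$ and $K^k\times\{1\}$ into $N_{2\varepsilon}$.

Let $H$ be the homotopy $v$ followed by $(t,s)\mapsto\Theta_2(\mu_t,s)$. It is continuous into $W(P_{j+1})$, starts at $u$, and maps $J$ into $W(N_{2\varepsilon})$. The linear homotopy from $H|_J$ to $H'=\pi_N\circ H|_J$ stays in $W(N_{2\varepsilon})$ and is constant on $\partial T\times\{0\}$. So Lemma \ref{crit} applies.
\end{proof}

\subsection{Removing the singularities}

\begin{proposition}\label{B}
The inclusion $\mathcal C\to\mathcal W$ is a weak homotopy equivalence.
\end{proposition}
\begin{proof}
Let $u:T\to W(P_j)$ be continuous, and suppose that $u|_{\partial T}$ is continuous into $\mathcal C_j$. Choose $\delta>0$ so that the closed $2\delta$-neighbourhood of $P_j$ in $\R^{\nu_j}$ lies in $O_j$. Then choose $\varepsilon\le\delta$ so that $|u_t(x)-u_t(y)|\le\delta$ whenever $t\in\partial T$ and $|x-y|\le\varepsilon$. Apply Theorem \ref{approx} in $\R^{\nu_j}$. For $t\in\partial T$, parts (b) and (c) give
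\begin{equation}\label{bd}
|\Psi(b)-u_t(x)|\le2\delta\ \text{ for }b\in\sigma(t,x),\qquad\|v_{t,s}-u_t\|_\infty\le2\delta.
\end{equation}
Together with (b), this shows that $\Psi(K^k\cup L)\subset O_j$.

The remaining simplices of $K$ have dimension at least $k+1$. By Lemma \ref{tower}(ii), the restriction of $\Psi$ to $K^k\cup L$ extends, one simplex at a time, to a continuous map $\Xi:K\to P_{j'}$ for some $j'>j$. Let $\Xi_1:\R^A\to\R^{\nu_{j'}}$ be smooth and uniformly close to $\Xi$ on $K$. Let $\chi:\R^A\to[0,1]$ be a smooth function which equals $1$ on $K^k\cup L$ and is supported in a small neighbourhood of that set. Then
$$\Psi_1=\chi\Psi+(1-\chi)\Xi_1$$
is smooth, agrees with $\Psi$ on $K^k\cup L$, and maps $K$ into $O_{j'}$.

Let $H$ be the homotopy $v$ followed by
\[ (t,s)\mapsto\Psi_1\big((1-s)\mu_t+s\kappa_t\big). \]
The argument of $\Psi_1$ lies in $\sigma(t,x)$ almost everywhere, so $H$ is continuous into $W(P_{j'+1})$. Its final stage $H(t,1)=\Psi_1\circ\kappa_t$ is continuous into $\mathcal C_{j'+1}$.

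For $t\in\partial T$ the maps $H(t,s)$ take values in $\R^{\nu_j}$, and $\|H(t,s)-u_t\|_\infty\le2\delta$ by \eqref{bd}. Define $H':J\to\mathcal C$ by
$$H'(t,s)=(1-s)u_t+sH(t,1).$$
On $T\times\{1\}$ and on $\partial T\times\{0\}$ it equals $H$. On $\part T\times[0,1]$ the linear homotopy from $H$ to $H'$ stays within $2\delta$ of $u_t$, so its values lie in $O_j$. So Lemma \ref{crit} applies.
\end{proof}

The last inclusion is handled by the classical smoothing argument, compare \cite{pal66}.

\begin{proposition}\label{C}
The inclusion $\mathcal C\to C(M;P)$ is a weak homotopy equivalence.
\end{proposition}
\begin{proof}
A continuous family $u:T\to C(M;P)$ takes values in some $P_j$. Suppose that $u|_{\partial T}$ is continuous into $\mathcal C_j$. Put $H(t,s)=S_{s\rho}u_t$, where $S_0$ is the identity. For small $\rho>0$ all these maps take values in $O_j$. Then $H$ is continuous into $C(M;P)$, and $H'=H|_J$ is continuous into $\mathcal C_{j+1}$.
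\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Propositions \ref{A}, \ref{B} and \ref{C}. The space $C^\infty(M;N)$ is included in all four terms of \eqref{zig}, compatibly with the arrows. This gives the second assertion.
\end{proof}

\begin{remark}\label{bdry}
If $M$ has boundary, let $M'$ be its double. Composition with the folding map $M'\to M$ and restriction to $M$ are continuous in $W^{1,p}$ and in $C^0$, and they do not enlarge ranges. They exhibit the diagram \eqref{zig} for $M$ as a retract of the diagram for $M'$. Retracts of weak equivalences are weak equivalences, and retracts of contractible spaces are contractible. So Theorems \ref{main} and \ref{contr} extend to $M$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{groups}]
(a) If $i\ge k$, every map $S^i\times M\to P$ extends to $D^{i+1}\times M$, because the additional cells have dimension at least $k+1$.

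(b) Here $P$ is a $K(\pi_1(N),1)$. The components of $C(M;P)$ and their fundamental groups are as stated, see \cite[Section 1.B]{hat02} and \cite{got69}. The higher groups vanish by (a).

(c) Here $P$ is a $K(\Z,n)$, and $\pi_iC(M;K(\Z,n))\cong H^{n-i}(M;\Z)$ by a theorem of Thom \cite{tho57}.

(d) Suppose that $\pi_i(N)=0$ for $[p]\le i<[q]$. A sequence $(P_j,O_j)$ as in Lemma \ref{tower} for $k=[q]$ then also has properties (i) and (ii) for $k=[p]$. With this choice, the diagram \eqref{zig} for $q$ maps to the one for $p$ by inclusions, and the map on $C(M;P)$ is the identity. Hence all four inclusions are weak equivalences.

Conversely, suppose that $\pi_i(N)\ne0$ for some $i$ with $[p]\le i<[q]$. The inclusion of $N$ in $\Wem qMN$ as the constant maps is injective on $\pi_i$. This follows from Theorem \ref{main} and evaluation at a point of $M$. Its composition with the inclusion into $\Wem pMN$ is zero on $\pi_i$ by (a). So the latter inclusion is not a weak equivalence.
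\end{proof}

\section{A contractibility result and further discussion}

If $N$ is $(k-1)$-connected, Proposition \ref{part} can be applied to a cover of the ambient space of the target. No averaging is then needed, and the whole of $\Wem pMN$ can serve as the parameter space. The construction is a version, continuous in the map, of the singular projections of Hardt and Lin \cite{har87} and Haj\l asz \cite{haj94}.

\begin{proof}[Proof of Theorem \ref{contr}]
If $\Wem pMN$ is contractible, then $C(M;P)$ is weakly contractible by Theorem \ref{main}. So is its retract $P$, and hence $\pi_i(N)=0$ for $i\le k-1$.

Conversely, assume that these groups vanish. Let $N\subset\R^\nu$, and choose $\delta>0$ so that $\pi_N$ is smooth near the closed neighbourhood $N_{5\delta}$. Let $\mathbb B$ be a closed ball containing $N$. Choose finitely many points $q_a\in\R^\nu$ and smooth functions $\beta_a:\R^\nu\to[0,1]$ with $\max_a\beta_a=1$ on $\mathbb B$, where $\beta_a$ is supported in the open ball of radius $\delta$ about $q_a$. Let $K$ be the nerve of these balls. Let $K_0$ be the subcomplex spanned by the vertices with $\dist(q_a,N)<3\delta$.

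The map $b\mapsto\pi_N(\sum_ab_aq_a)$ on $K_0^k$ extends to a continuous map $K^k\to N$, because $N$ is $(k-1)$-connected. Smoothing and projecting to $N$, we get a smooth map $\Psi$ with $\Psi(K^k)\subset N$ which differs from the given map by at most $\delta$ on $K_0^k$. Suppose that $\dist(y,N)<2\delta$, and that $b\in K^k$ has $\beta_a(y)>0$ whenever $b_a>0$. Then $b\in K_0^k$ and $|\sum_ab_aq_a-y|\le\delta$, so
\begin{equation}\label{five}
|\Psi(b)-y|\le5\delta.
\end{equation}

Let $Z$ be the set of pairs $z=(g,h)\in C^1(M;\mathbb B)\times(0,r_0]$ with $|\nabla g|\le\Lambda_1/h$. By \eqref{moll} we can fix $\Lambda_1$ so that $(S_ru,r)\in Z$ for all $u\in W(N)$ and all $r$. Apply Proposition \ref{part} to $\lambda_a(z,x)=\beta_a(g(x))$, giving each index its own colour. Let $\chi:\R^\nu\to[0,1]$ be smooth, equal to $0$ on $N_\delta$ and to $1$ where $\dist(\cdot,N)\ge2\delta$. Put
\[ G(g,h)=g+\chi(g)\big(\Psi(\mu_{(g,h)})-g\big). \]
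By \eqref{five}, $G$ maps $Z$ into $W(N_{5\delta})$, and it is continuous.

For $u\in W(N)$ the difference $G(S_ru,r)-S_ru$ vanishes outside the set $E_r(u)$ defined with $\varepsilon=\delta$. It is bounded, and its gradient is at most $C(r^{-1}+|\nabla\mu_z|)$, where $z=(S_ru,r)$. The set $E_r(u)$ is covered by at most $Cr^{-m}|E_r^+(u)|$ balls of radius $4r$. So Proposition \ref{part}(b), with $\varphi=1$, gives
\[ \|G(S_ru,r)-S_ru\|^p\le Cr^{-p}|E_r^+(u)|. \]
By Lemma \ref{thin}, $G(S_ru,r)\to u$ as $r\to0$, uniformly on compact subsets of $W(N)$. Therefore
$$(u,r)\mapsto\pi_N\circ G(S_ru,r)$$
extends continuously to $W(N)\times[0,r_0]$, and is the identity at $r=0$. Fix a point $q\in N$ and continue with
$$(u,s)\mapsto\pi_N\circ G\big((1-s)S_{r_0}u+sq,\,r_0\big),\qquad0\le s\le1.$$
At $s=1$ every $u$ is sent to the constant map $q$.
\end{proof}

For general $N$ the equivalence in Theorem \ref{main} is only a weak one. This determines all homotopy groups and all singular homology and cohomology groups. To get a homotopy equivalence it would be enough to know that $\Wem pMN$ is an absolute neighbourhood retract. Our proof does not give this, because the constants in Section 3 depend on the number $n$ of parameters. We also leave open the case of the spaces $W^{s,p}(M;N)$ with $1\le sp<m$, for which the natural candidate is $C(M;\tau_{[sp]-1}N)$.

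\end{document}
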